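# The velocity of the saturation front in the two-dimensional dipole cascade

Claude

*Autonomous unpublished manuscript*

**Abstract.** With gluon saturation, parton evolution is expected to behave like a one-dimensional reaction-diffusion process with $N\sim1/\alpha_s^2$ particles per site. The resulting prediction for the saturation scale rests on toy models, on the neglect of the impact parameter, and on a guess for one constant. We prove this prediction for the color dipole cascade, with the exact leading-order kernel in the full transverse plane. For a broad class of local saturation rules, the saturation exponent at fixed impact parameter is almost surely
$$\chi'(\gamma_0)-\frac{\pi^2\gamma_0\chi''(\gamma_0)}{2(\ln N+3\ln\ln N)^2}+O\!\left(\frac{\ln\ln\ln N}{\ln^3N}\right).$$
The rule need not be monotone, and may depend on the whole history of the event.

**Contents**

1. The dipole cascade with saturation
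2. A branching random walk at fixed impact parameter
3. Bounding the velocity from above
4. Bounding the velocity from below
5. Conclusion

Appendix: Proofs of the geometric lemmas

## 1. The dipole cascade with saturation

We first recall the free cascade, then add saturation and state the theorem.

### 1.1 Free evolution

A dipole $d=(x_0,x_1)$ is a pair of points of the transverse plane $\mathbb C$, with size $r=|x_{01}|$. Let $Y$ be the rapidity. Per unit of $\bar\alpha Y$, the dipole splits into $(x_0,x_2)$ and $(x_2,x_1)$ at the rate [2]
$$\frac{|x_{01}|^2}{|x_{02}|^2|x_{12}|^2}\,\frac{d^2x_2}{2\pi}.\tag{1}$$
For $0<\gamma<1$, the mean of $\sum r^{2\gamma}$ grows like $e^{\chi(\gamma)\bar\alpha Y}$, with
$$\chi(\gamma)=2\psi(1)-\psi(\gamma)-\psi(1-\gamma).$$
We denote by $\gamma_0\simeq0.63$ the solution of $\gamma_0\chi'(\gamma_0)=\chi(\gamma_0)$.

The total rate (1) is infinite. The cascade is built as a branching Lévy process [3]: one follows the larger product of each splitting, and the smaller one starts an independent line. We use its standard properties, namely the branching property, the many-to-one formula, and the covariance under Möbius maps inherited from (1) [4].

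### 1.2 Saturation rules

To each dyadic square of side $s=2^{-k}$, $k\in\mathbb Z$, we attach a *cell*. It consists of the dipoles with center in the square and size in $[s,2s)$. The cell *covers* $b$ if its square contains $b$.

Fix $\delta>0$, and call *step $n$* the evolution from $\bar\alpha Y=(n-1)\delta$ to $n\delta$. During a step, each dipole develops an independent free cascade, whose end products are its *offspring*. A *saturation rule* then removes some of the offspring. The process is therefore a subpopulation of a free cascade.

The rule may be random and may use all information except the future cascades. Write $\mathcal N(d)$ for the number of offspring received by the cell of $d$. We require, for some $\kappa\ge1$:

**(R1)** Given the past and the offspring, any finite set $\mathcal S$ of offspring is entirely removed with probability at most $\prod_{d\in\mathcal S}\kappa\mathcal N(d)/N$.

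**(R2)** A cell that receives $\mathcal N$ offspring keeps at least $\min(\mathcal N,N)/\kappa$ and at most $\kappa N$ of them.

Here are two examples.

- *Selection.* A cell with more than $N$ offspring keeps $N$, chosen in any way.
- *Recombination.* Each pair in a cell interacts independently with probability $1/N$. One chooses disjoint interacting pairs, removes one member of each, and then cuts the cell down to $N$. Here $\kappa=2$.

### 1.3 The theorem

Let $1/Q_s(b,Y)$ be the side of the smallest cell covering $b$ that has received at least $N$ offspring in some step up to rapidity $Y$. Put
$$V(\ell)=\chi'(\gamma_0)-\frac{\pi^2\gamma_0\chi''(\gamma_0)}{2\ell^2}.$$

**Theorem.** *For given $\delta$ and $\kappa$, there is a constant $C$ such that the following holds for all large $N$. Take any rule obeying (R1) and (R2), any finite nonempty initial state, and any point $b$ that is not an endpoint of an initial dipole. Then, almost surely,*
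$$\limsup_{Y\to\infty}\left|\frac{\ln Q_s^2(b,Y)}{\bar\alpha Y}-V(\ln N+3\ln\ln N)\right|\le C\,\frac{\ln\ln\ln N}{\ln^3N}.\tag{2}$$

Expanding $V$ gives
$$\chi'(\gamma_0)-\frac{\pi^2\gamma_0\chi''(\gamma_0)}{2\ln^2N}+\pi^2\gamma_0\chi''(\gamma_0)\frac{3\ln\ln N}{\ln^3N}.$$
This is the velocity obtained heuristically in one dimension in [6] and conjectured for QCD in [1]. The error in (2) is negligible compared with the last term. The ratio in (2) need not converge, since the rule may change with the rapidity.

From now on $b=0$, $L=\ln N$, and $N$ is large. The constants $c,C>0$ depend only on $\delta$ and $\kappa$, and $f\asymp g$ means $cg\le f\le Cg$.

## 2. A branching random walk at fixed impact parameter

We look for a coordinate in which the free cascade, seen from $b$, is exactly a one-dimensional branching random walk. We then build test functions that also control the remaining geometry.

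### 2.1 Position and shape of a dipole

Define
$$X=\ln\frac{|x_{01}|^2}{|x_0|^2|x_1|^2},\qquad \Delta=\ln\frac{|x_{01}|^4}{|x_0|^2|x_1|^2},\qquad R=\max(|x_0|,|x_1|).$$
Thus $X=\ln(1/r^2)+\Delta$. The *shape* $\Delta$ is very negative for a small dipole far from $b$. It is very positive for a dipole with one endpoint close to $b$. Three facts follow from the triangle inequality.

- **(G1)** $R\le2re^{|\Delta|/4}$. Hence the dipoles with $|\Delta|\le H$ and $X$ in a unit interval lie in a number of cells bounded in terms of $H$.
- **(G2)** In a cell covering $b$, $\Delta\ge-\ln16$.
- **(G3)** Call *reference cell* of side $s$ the one whose square contains the point $10s$. Its dipoles obey $|\Delta|\le H_0$ and $|X-\ln(1/s^2)|\le H_0$, for a numerical constant $H_0$.

The inversion $x\to1/x$ turns $X$ into $\ln r^2$. The increments $X'-X$ of the offspring $d'$ of $d$ therefore have a joint law independent of $d$, and
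$$\mathbb E\sum_{d'}e^{\gamma(X'-X)}=e^{\delta\chi(\gamma)}.\tag{3}$$

For $1<p\le2$, the Burkholder–Davis–Gundy (BDG) inequality bounds the $p$-th moment of a pure-jump martingale by the summed $p$-th moments of its jumps. Apply it to the martingale associated with (3). The integral
$$\int\frac{d^2w}{|w|^2|1-w|^2}\Big||w|^{2\gamma}+|1-w|^{2\gamma}-1\Big|^p$$
converges when $p\gamma<1$, so
$$\mathbb E\Big(\sum_{d'}e^{\gamma(X'-X)}\Big)^p<\infty\qquad(p\gamma<1).\tag{4}$$
We shall use $p=5/4$.

Set $\xi=\gamma_0(X'-X)-\delta\chi(\gamma_0)$, and define the law of a *tagged* offspring by
$$\hat{\mathbb E}f(d')=\mathbb E\sum_{d'}e^{\xi}f(d').$$
By (3), under this law $\xi$ has mean zero and variance $\sigma^2=\delta\gamma_0^2\chi''(\gamma_0)$. Moreover $\hat{\mathbb E}e^{|\xi|/2}<\infty$.

### 2.2 Three geometric lemmas

The following lemmas are proved in the Appendix. The first says that the shape relaxes. It relies on $\gamma_0>\frac12$.

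**Lemma 1.** *There are $\nu,\eta_0>0$, $\rho\in(0,1)$ and $C_0$ such that $D=e^{\nu\Delta}+e^{-\nu\Delta}$ satisfies*
$$\hat{\mathbb E}\big[e^{\eta_0(|\xi|+2)}D(d')\big]\le\rho D(d)+C_0 .$$

**Lemma 2.** *(a) Suppose that a dipole of size $r$ and the square of a cell of side $s$ lie in a common disc of radius $R_0$. Then the dipole has an offspring in that cell with probability at least $c\,(\min(r,s)/R_0)^{C_*}$, where $C_*$ depends only on $\delta$.*

*(b) A dipole in the reference cell of side $s$ sends at least $N$ offspring into the cell of side $s$ covering $b$ with probability at least some $p_N>0$.*

**Lemma 3.** *Let $d$ be a dipole kept at some step, and put $h(d)=\ln(2R/r)\ge0$. There is a stopping time, $\tau\ge1$ steps later, at which a reference cell, of side $s$, keeps a dipole. Conditionally on the past,*
$$\|\tau\|_2+\big\|\ln_+(s/R(d))\big\|_2\le C\,(1+h(d)).$$

We fix once and for all $\eta>0$ with
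$$\eta\le\min(\eta_0/2,\,1/8),\qquad 1/\eta\ge3+2C_*/\nu.\tag{5}$$

### 2.3 Test functions in a moving strip

Let $\ell$ be large and $\theta=\pi^2\sigma^2/(2\ell^2)$. In the *frame* labeled by $a\in\mathbb R$, the *position* of a dipole at step $n$ is
$$y=\gamma_0\big(X-n\delta V(\ell)\big)-a.$$
An offspring has position $y'=y+\xi+\theta$. Hence
$$\mathbb E\sum_{d'}e^{y'}f(y',d')=e^y\,\mathcal Tf(y,d),\qquad \mathcal Tf=e^\theta\,\hat{\mathbb E}f(y+\xi+\theta,d').$$
By Lemma 1, any positive function $f(y)$ such that $\ln f$ is $\eta_0$-Lipschitz satisfies
$$\mathcal T(fD)\le f\,(\rho D+C_0).\tag{6}$$

Put $m=\min(y,\ell-y)$, and write $m_\pm$ for its positive and negative parts. Let $\varphi(y)=\frac\ell\pi\sin\frac{\pi y}\ell$ on $[0,\ell]$, and $\varphi=m$ elsewhere. Define also
$$q=\ln(1+e^{-\eta y})+\ln(1+e^{-\eta(\ell-y)}),\qquad \zeta=\ell^{-2}+e^{-\eta m_+},\qquad f_\pm=\varphi\pm(B+q).$$

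The function $\varphi''=-(\pi/\ell)^2\max(\varphi,0)$ is $\pi^2\ell^{-2}$-Lipschitz. Taylor's formula therefore gives
$$\mathcal T\varphi-\varphi=-\theta m_-+O\big(\ell^{-2}+\theta^2m_-\big).$$
The function $q$ is convex, with $|q'|\le\eta$ and $q''\ge ce^{-\eta|m|}$. Since $\xi$ is centered,
$$\mathcal Tq-q\ge ce^{-\eta|m|}-C\ell^{-2}.$$
Finally $\mathcal TB-B\ge B\theta$. We choose the constant $B$ large enough to absorb the $\ell^{-2}$ errors, and set $B'=2B+4$. Then $f_+<0$ for $m<-B'$, and for large $\ell$,
$$\pm(\mathcal Tf_\pm-f_\pm)\ge c_1\zeta\qquad\text{when }m\ge-B'.\tag{7}$$

**Lemma 4 (subsolution).** *For a small constant $\varepsilon_1$, let*
$$\Omega=\{(y,d):\varepsilon_1\zeta D\le\rho f_+\},\qquad U=(f_+-\varepsilon_1\zeta D)\mathbf 1_\Omega.$$
*Then $\Omega$ contains $\{0\le y\le\ell,\ |\Delta|\le H_0\}$. On $\Omega$ we have $m\ge-B'$ and*
$$\mathcal TU\ge U+\tfrac12c_1\zeta,\qquad U\asymp1+|m|,\qquad|\Delta|\le C+\nu^{-1}\min(2\eta y_+,\,3\ln\ell).\tag{8}$$

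*Proof.* We have $U\ge f_+-\varepsilon_1\zeta D/\rho$ everywhere. By (6) and (7), on $\Omega$,
$$\mathcal TU\ge f_++c_1\zeta-\varepsilon_1\zeta D-\varepsilon_1C_0\zeta/\rho .$$
This is the first inequality when $\varepsilon_1$ is small. On $\Omega$ we also have $(1-\rho)f_+\le U\le f_+$ and $f_+\ge\varepsilon_1\zeta$, which gives $U\asymp1+|m|$. The bound on $\Delta$ follows from $e^{\nu|\Delta|}\le D\le C(1+|m|)/\zeta$. The inclusion holds because $f_+\ge B$ and $\zeta\le2$ on $[0,\ell]$. ∎

**Lemma 5 (supersolution).** *There are constants $y_0,y_1,H$ and a function $F$ with $0\le F\le Ce^{2\eta y}D$, such that $F\ge c$ for $y\ge0$ and*
$$\mathcal TF\le F+C\,\mathbf 1\{|\Delta|\le H,\ y\le y_1\}\qquad\text{for }y<\ell-y_0.$$

*Proof.* Let
$$G=\max(f_-,0)+e^{-3\eta y_0}\mathbf 1\{y\ge\ell-y_0\}.$$
Then $0\le G-f_-\le Ce^{-3\eta m}$, with $C$ independent of $y_0$. Take $y_0$ large. On $[y_0,\ell-y_0)$ we have $G=f_-\ge1$, and (7) gives $\mathcal TG\le G-\frac12c_1e^{-\eta y}$. For $y<y_0$, the bound $G\le Ce^{2\eta y}$ gives $\mathcal TG\le C_1e^{-2\eta|y|}$.

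Set $F=G+C_1e^{-2\eta|y|}D$. Choose $H$ so that $(1-\rho)D\ge C_0+1$ for $|\Delta|>H$. By (6), $\mathcal T$ increases the second term of $F$ by at most
$$C_1e^{-2\eta|y|}\big(-1+(C_0+1)\mathbf 1\{|\Delta|\le H\}\big).$$
The negative part cancels $\mathcal TG$ for $y<y_0$. The positive part is smaller than $\frac12c_1e^{-\eta y}$ beyond some $y_1\ge y_0$. ∎

> **Intermediate recap.** The coordinate $X$ performs an exact branching random walk. The shape affects the test functions only through the terms containing $D$. The supersolution has a source, but only on dipoles whose number is limited by (R2).

*To go further.* The sine profile comes from the cutoff theory of [5]. Its use as a weight in a strip is due to [7] and [8], where the width $\ln N+3\ln\ln N$ appears. Lemma 1 is a Foster–Lyapunov estimate for a random affine recursion.

## 3. Bounding the velocity from above

Saturated cells inject weight at the rear of the strip at a rate of order $Ne^{-\ell}$. We choose $\ell$ so that this costs at most $O(L^{-3})$ in velocity.

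### 3.1 A potential for the front

Take $\ell=L+3\ln L+\ln\ln L$. Summing over the dipoles kept at step $n$, set
$$Z_n(a)=C_2\sum e^{y-\ell}F(y,d),\qquad \Phi_n=\int_{\mathbb R}e^{a/\ell}\min\big(1,Z_n(a)\big)\,da .$$
The constant $C_2$ is such that any dipole with $y\ge\ell-y_0$ contributes at least 1. The bound $F\le Ce^{2\eta y}D$ and Lemma 1 give $\mathbb E\Phi_n<\infty$.

If $Z_n(a)<1$, all dipoles have $y<\ell-y_0$. Removal only lowers $Z$, so Lemma 5 gives, conditionally on step $n$,
$$\mathbb E\,Z_{n+1}(a)\le Z_n(a)+C\sum_{|\Delta|\le H}e^{y-\ell}\mathbf 1\{y\le y_1\}.\tag{9}$$

### 3.2 Growth of the potential

Let $a_*=\inf\{a:Z_n(a)<1\}$, and denote by $y_*$ the positions in the frame $a_*$. Then $y_*\le\ell$ and $\Phi_n\ge\ell e^{a_*/\ell}$. The integrand of $\Phi$ cannot increase where $Z_n(a)\ge1$. Integrating (9) over the other values of $a$, all at least $a_*$, we get
$$\mathbb E\,\Phi_{n+1}-\Phi_n\le Ce^{a_*/\ell}e^{-\ell}\sum_{|\Delta|\le H}\min(1,e^{y_*}).$$

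For $n\ge1$, at most $CN$ terms have $y_*\in[k,k+1)$, by (G1) and (R2). For $k\ge1$ their number is also at most $Ce^{\ell-k}$, because $Z_n(a)<1$ for some $a\in[a_*,a_*+1]$. The sum is thus at most $CN(\ell-L)$.

Since $Ne^{-\ell}(\ell-L)\le CL^{-3}$, we obtain
$$\mathbb E\,\Phi_{n+1}\le\Big(1+\frac C{\ell L^3}\Big)\mathbb E\,\Phi_n .$$
Markov's inequality and the Borel–Cantelli lemma give $\limsup_n(\ell/n)\ln\Phi_n\le CL^{-3}$ almost surely.

A dipole at position $y$ in the frame $a=0$ forces $\Phi_n\ge e^{(y-\ell)/\ell}$. By (G2) and (R2), a cell of side $s$ that covers $b$ and receives offspring keeps a dipole with $X\ge\ln(1/s^2)-C$. Therefore
$$\limsup\frac{\ln Q_s^2}{\bar\alpha Y}\le V(\ell)+\frac C{L^3}\le V(L+3\ln L)+C\,\frac{\ln\ln L}{L^3}.$$

> **Intermediate recap.** This is the upper half of (2). It uses only (R2).

## 4. Bounding the velocity from below

We now follow a marked subpopulation in a slightly narrower strip and show that it survives for a long time.

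### 4.1 General considerations

Near the rear of a strip of width $\ell$, a population that just sustains itself has about $e^\ell/\ell^3$ dipoles per cell. This is below $N$ when $\ell$ is slightly less than $L+3\ln L$. However, unmarked dipoles may crowd the same cells and cause the removal of marked ones. No monotonicity is available to exclude this.

The remedy is that a crowded cell contains enough dipoles to replace what it destroys. We mark some of their offspring, a little ahead of the crowded region. The replacements are sorted into classes, each with its own rear boundary.

### 4.2 Marks and credits

With a constant $A$ to be chosen, take
$$\ell=L+3\ln L-A\ln\ln L,\qquad\text{so that}\qquad N\ge\tfrac12(\ln\ell)^Ae^\ell\ell^{-3}.$$
Set
$$M=(\ln\ell)^2,\qquad\Lambda=(\ln\ell)^5,\qquad\beta_j=\frac j\eta\ln\Lambda,\qquad g_j=\min(M,\Lambda^{j+1}\ell^{-3}).$$
Let $J$ be the first index with $g_J=M$. Then $\beta_J\le C\ln\ell$ and $\Lambda^{2J}\ge\ell^3$.

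A marked dipole has a *class* $j\in\{0,\dots,J\}$ and satisfies $(y-\beta_j,d)\in\Omega$. In particular $y\ge\beta_j-B'$. Its *weight* is $e^{y-\ell}$ and its *value* is
$$u=\varepsilon\,e^{y-\ell}\,U(y-\beta_j,d).$$
A marked offspring is *endangered* if
$$\mathcal N(d)\ge c_2N\omega(y),\qquad\omega(y)=\max(e^{-2\eta y_+},\ell^{-3}).$$
The constants $\varepsilon$ and $c_2$ are small, and are fixed in Section 4.5 independently of $A$.

A *run* starts from a dipole in a reference cell. We mark it in class 0 and choose the frame so that it has $y=\ell$. Each step then consists of four operations.

1. **Inheritance.** An offspring of a marked dipole receives the class of its parent if $y<\ell/3$, and class 0 otherwise. It is marked if its value is positive.

2. **Payment.** Suppose that the previous step issued a credit of class $j$ on some cell. Take a reference cell whose dipoles have $\beta_j\le y\le\beta_j+C$. Consider the offspring sent there by the dipoles kept in the credited cell. Mark some of them in class $j$, with total value between $2g_j$ and $3g_j$. If there are too few, the payment *fails*. In either case the credit is cancelled.

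3. **Sweep.** If some marked offspring is endangered, the highest one is the *trigger*, at position $y^*$.
   - If $y^*<\beta_{J-1}-B'$, let $j\ge1$ be the least index with $y^*<\beta_j-B'$. Unmark all dipoles below $\beta_j-B'$.
   - Otherwise set $j=J$ and unmark all dipoles. Then increase $a$ until $y^*=\beta_{J-1}-B'$.

   In both cases, issue a credit of class $j$ and value $g_j$ on the cell of the trigger.

4. **Removal and trimming.** The saturation rule acts. Then we unmark dipoles one at a time until the total value, credit included, is at most $M+1$.

In this section $Z_n$ denotes the total value, credit included, after $n$ steps of the run. The marks have no influence on the process, and the frame only moves forward.

After a sweep, no marked dipole is endangered. No marked dipole remains in the cell of the trigger either: it would lie above $y^*$, and would be endangered because $\omega$ is nonincreasing.

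### 4.3 The credits can be paid

**Lemma 6.** *If $A$ is large enough, a payment fails with probability at most $e^{-\ell}$.*

*Proof.* Consider a credit of class $j$. By (8) and $\Lambda^{2J}\ge\ell^3$, the trigger has
$$|\Delta|\le C+\frac{2j}\nu\ln\Lambda .$$
By (R2), its cell keeps at least $cN\Lambda^{-2j}$ dipoles.

The target positions exceed $y^*$ by at most $\beta_1+C$. By (G1) and (G3), Lemma 2(a) applies to each kept dipole with
$$\ln\frac{R_0}{\min(r,s)}\le|\Delta|+2\beta_1+C.$$
These dipoles reach the target independently. The mean number that do so is at least
$$cN\,\Lambda^{-2j-2C_*j/\nu-2C_*/\eta}.$$

Each new mark has value $\asymp e^{\beta_j-\ell}$. The number needed is therefore at least $e^{\ell/2}$ and at most
$$C\,\Lambda^{j+1-j/\eta}\,e^\ell\ell^{-3}.$$
By (5), the choice $A=6+10C_*/\eta$ makes the mean at least twice the number needed, for all $j$. Chernoff's bound concludes the proof. ∎

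### 4.4 The credits cover the losses

We use the following ballot estimate [9, Lemma A.1]. For a centered random walk $S_k$ with finite positive variance, and for $\alpha\ge0$, $\alpha'\ge-\alpha$, $k\ge1$,
$$\mathbb P\Big(\min_{l\le k}S_l\ge-\alpha,\ S_k\le\alpha'\Big)\le C\,\frac{(1+\alpha)(1+\alpha+\alpha')^2}{k^{3/2}}.\tag{10}$$
Below, $S_k$ is the walk with steps $\xi$ under $\hat{\mathbb P}$.

**Lemma 7.** *Fix a step $n$ of the run. Except with probability $e^{-c(\ln\ell)^2}$, the following holds for all $1\le j<J$: just before the sweep, the marked dipoles below $\beta_j-B'$ have total value at most $g_j$.*

*Proof.* Let $k_0=\lfloor\ell^2/(\ln\ell)^2\rfloor$, so that $k_0\theta\le1$. The dipoles in question have class less than $j$. Trace each one back through its marked ancestors for $k_0$ steps, or until the beginning of its marked line. The frame is not shifted along such a line, since a shift erases all marks. There are two cases.

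*Lines that visit $y\ge\ell/3$.* This case includes the lines that go back to the initial dipole. At the end of any step, the marked dipoles have total weight at most $CM$. By the many-to-one formula, these lines contribute a mean weight of at most
$$Ck_0M\max_{k\le k_0}\hat{\mathbb P}(S_k\le-\ell/4)\le e^{-c(\ln\ell)^2}.$$
Their weight is thus below $\ell^{-3}$, except with probability $e^{-c(\ln\ell)^2}$.

*Lines that stay below $\ell/3$.* Such a line keeps its class $i$ and stays in $[\beta_i-B',\ell/3)$. Its founder belongs to one of at most $k_0+1$ batches:

- the dipoles marked at the end of step $n-k_0$, of total value at most $M+1$;
- the dipoles of one later payment of class $i<j$, of total value at most $3g_{j-1}$.

For each batch, consider all free descendants whose lines stay in their respective intervals, in the frame in force when the batch was formed. Let $W$ be their weight below $\beta_J$ at step $n$. It dominates the contribution of the batch.

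Take a founder at position $y$, of value $u$, born $k$ steps before $n$. By (10) and (8), its mean contribution to $W$ is at most
$$Ce^{y-\ell}(1+|y-\beta_i|)\,\beta_J^2(1+k)^{-3/2}\le Cu\,\beta_J^2(1+k)^{-3/2}.$$
Since $(M+1)k_0^{-3/2}\le Cg_0$, the conditional means of the relevant batches add up to at most $C\beta_J^2g_{j-1}$.

To control the fluctuations of $W$, reveal the offspring of one dipole at a time. By (4), a dipole at $y$ contributes a martingale increment whose $p$-th moment is at most
$$Ce^{p(y-\ell)}\le Ce^{-\ell/6}e^{y-\ell}.$$
The mean total weight of the descendants is at most $CM$ at each step. Conditionally on the batch, the BDG inequality gives
$$\mathbb E|W-\mathbb EW|^p\le Ck_0Me^{-\ell/6}.$$
By a union bound, every batch is within $\ell^{-6}$ of its conditional mean, except with probability $e^{-c\ell}$. No independence between batches is needed.

Outside these exceptional events, the total weight is at most $C\beta_J^2g_{j-1}$. The value is then at most $C\beta_J^3g_{j-1}\le\Lambda g_{j-1}=g_j$. ∎

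### 4.5 Survival of the marked population

**Lemma 8.** *For $T=\lceil\ell^5\rceil$, we have $\mathbb P(Z_T>0)\ge c$.*

*Proof.* Define the discounted value $\tilde u=(1-2\kappa c_2\omega(y))\,u$. For small $c_2$, we have $\tilde u\ge u/2$.

*Inheritance.* Take a marked dipole of class $i$, position $y$ and value $u$. Let $\Sigma$ be the sum of $\tilde u$ over the offspring that inherit a mark from it.

If $i\ge1$, the change of class loses nothing for $\ell/3\le y'\le2\ell/5$. Indeed $f_+$ increases and $\zeta$ decreases on $[\ell/4,2\ell/5]$, so that $U(y',d')\ge U(y'-\beta_i,d')$. Jumps from $y<\ell/3$ to $y'>2\ell/5$ change $\mathcal TU$ by $O(e^{-c\ell})$.

The discount changes $\mathcal TU$ by at most $Cc_2\zeta(y-\beta_i)$, because $\omega U\le C\zeta$ and $\omega$ is nonincreasing. For small $c_2$, (8) therefore gives
$$\mathbb E\Sigma\ge u+\tfrac14c_1\varepsilon\,e^{y-\ell}\zeta(y-\beta_i).$$

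Every value is at most $C\varepsilon e^{9(y-\ell)/10}$, and in particular at most 1 for small $\varepsilon$. By (4),
$$\mathbb E\Sigma^p\le C\varepsilon^pe^{9(y-\ell)/8}\le C\varepsilon^pe^{y-\ell}\zeta(y-\beta_i).$$
The last step uses $\eta\le1/8$ in class 0, and $y<\ell/3$ in the other classes. Since $e^{-\Sigma}\le1-\Sigma+\Sigma^p$, a small $\varepsilon$ ensures
$$\mathbb Ee^{-\Sigma}\le e^{-u}.\tag{11}$$
Distinct marked dipoles give independent variables $\Sigma$.

*Payment and sweep.* A successful payment replaces a credit by at least as much discounted value. Outside the exceptional event of Lemma 7, a sweep with $j<J$ removes no more than the credit it issues. A sweep with $j=J$ leaves the total value $M$.

*Removal.* The remaining marked dipoles are not endangered. Expanding the product and using (R1), we find, given the offspring,
$$\mathbb E\prod\big(1+(e^u-1)\mathbf 1_{\rm removed}\big)\le\prod(1+2\kappa c_2\omega u).$$
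Hence $\mathbb E\exp(-\sum_{\rm kept}u)\le\exp(-\sum\tilde u)$.

*Trimming.* If any dipole is trimmed, the total value remains at least $M$.

Combining these facts with (11) and Lemmas 6 and 7,
$$\mathbb Ee^{-Z_{n+1}}\le\mathbb Ee^{-Z_n}+2e^{-M}+e^{-\ell}+e^{-c(\ln\ell)^2}.$$
Since $Z_0\ge c$, it follows that $\mathbb P(Z_T=0)\le e^{-c}+o(1)$. ∎

### 4.6 From one run to infinite rapidity

We stop a run after $T$ steps, or earlier if $Z$ vanishes. As long as $Z>0$, there is a kept dipole that is either marked or in the cell of a trigger. Call it the *witness*.

By (8) and (G1), the witness has $h\le C\ln\ell$. If the run began $n$ steps earlier in the reference cell of side $s$, the witness also satisfies
$$\ln(1/R^2)\ge\ln(1/s^2)+n\delta V(\ell)-C\ell .$$

At the last step of the run, take the largest offspring of the previous witness, and then a kept dipole in its cell. In passing from a dipole to its largest offspring, the increases of $h$ and $\ln R$ have exponential tails, by (A3) below. Their maximum over $T$ steps is therefore $O(\ln\ell)$ in $L^2$. We now apply Lemma 3 and start a new run. The first run is started in the same way from an initial dipole.

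Let the $i$-th run start at step $n_i$, in the reference cell of side $s_i$. Put
$$P_i=\ln(1/s_i^2)-n_i\delta V(\ell).$$
Conditionally on the past, we have shown that
$$\|(P_i-P_{i+1})_+\|_2\le C\ell,\qquad\|n_{i+1}-n_i\|_2\le CT,\qquad\mathbb P(n_{i+1}-n_i\ge T)\ge c.$$
The strong law for martingales gives $P_i\ge-C\ell i$ and $n_i\ge cTi$ for all large $i$. Hence
$$\liminf_i\frac{\ln(1/s_i^2)}{n_i\delta}\ge V(\ell)-C\ell^{-4}.$$

By Lemma 2(b), the cell of side $s_i$ covering $b$ receives at least $N$ offspring at step $n_i+1$ with conditional probability at least $p_N$. By Borel–Cantelli, the gaps between successful indices are $O(\ln i)$, and $n_{i+1}-n_i=O(i^{2/3})$. Every large $n$ is thus preceded by a successful $n_i$ with $n_i/n\to1$. We conclude that
$$\liminf\frac{\ln Q_s^2}{\bar\alpha Y}\ge V(\ell)-C\ell^{-4}\ge V(L+3\ln L)-C\,\frac{\ln\ln L}{L^3}.$$
Together with Section 3, this proves the theorem. ∎

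> **Intermediate recap.** The marked population has weight of order $\ell^{-3}$ near its rear boundary, up to powers of $\ln\ell$. A crowded cell can repay this much once $N$ exceeds $e^\ell/\ell^3$ by a suitable power of $\ln\ell$. This fixes the coefficient 3.

*To go further.* Comparison with a killed branching random walk, restarted from time to time, is a standard method; see [10], and [11] for local regulation. We have not seen the hierarchy of credits used before.

## 5. Conclusion

### 5.1 Summary

The one-dimensional velocity formula holds at fixed impact parameter in the two-dimensional dipole cascade, including its $3\ln\ln N$ term. The transverse geometry, the step $\delta$ and the choice of rule can change the velocity by no more than multiplying or dividing $N$ by a power of $\ln\ln N$ would.

### 5.2 Historical note

Brunet and Derrida found the $1/\ln^2N$ correction with a cutoff [5]. It entered QCD through the work of Mueller and Shoshi [12] and of Iancu, Mueller and Munier [13]. The next term comes from the phenomenological theory of Brunet, Derrida, Mueller and Munier [6], reviewed in [1].

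The closest earlier work is that of Munier, Salam and Soyez [14]. They pointed out that the transfer to QCD assumes locality in impact parameter. They tested this numerically in a toy model with one transverse dimension, and found differences consistent with a rescaling of $N$. Mueller and Munier then studied a hierarchical model with capped cells [15], on which our cells are modeled.

The rigorous results closest to ours are one-dimensional:

- Bérard and Gouéré proved the first correction for branching random walks with selection [10]. Ding and Shi recently extended it to branching Lévy processes [18].
- Mueller, Mytnik and Quastel proved it for the noisy FKPP equation, with an error of order $\ln\ln N/\ln^3N$ [16]. That error is as large as the term determined here.
- Berestycki, Berestycki and Schweinsberg [8], and Maillard [17], described Brownian models on the time scale $\ln^3N$, where the shift $3\ln\ln N$ is visible.

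We know of no published proof of either correction for a saturated dipole cascade with impact parameter.

### 5.3 Remarks and prospects

The theorem concerns rules that remove dipoles at regularly spaced rapidities. It does not derive the saturation mechanism of QCD. It also does not cover vetoed splittings or color reconnections.

We have not addressed the cumulants of $\ln Q_s^2$ or diffusive scaling. We expect that the error in (2) can be reduced to $O(1/\ln^3N)$, but we have not proved this.

## Appendix: Proofs of the geometric lemmas

### A.1 Relaxation of the shape (Lemma 1)

Apply the Möbius map that sends $(b,x_0,x_1)$ to $(\infty,0,1)$, and let $z$ be the image of $\infty$. The tagged offspring becomes a dipole $(w_0,w_1)$, whose law does not depend on $z$. We have
$$e^{-\Delta}=|z|^2|z-1|^2,\qquad e^{-\Delta'}=\frac{|z-w_0|^2|z-w_1|^2}{|w_{01}|^4},\qquad e^{X'-X}=|w_{01}|^2.$$
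The tagged dipole is a jump process. In units where it is $(0,1)$, the endpoint 0 jumps to $w$ at the rate (1) multiplied by $|1-w|^{2\gamma_0}$, and symmetrically for the other endpoint. Throughout, $\nu$ is small.

*Positive shapes.* Since $\Delta=X+\ln r^2$, Hölder's inequality and (3), for $X$ and for $\ln r^2$, give
$$\hat{\mathbb E}e^{\nu(\Delta'-\Delta)}\le e^{\delta[\chi(\gamma_0+2\nu)-\chi(\gamma_0)]}.\tag{A1}$$

Almost surely $w_0,w_1\notin\{0,1\}$. Indeed, both endpoints start jumping at once. Moreover, by (3) centered at any given point, a dipole with no endpoint there almost surely has no descendant with an endpoint there.

As $\Delta\to+\infty$, the point $z$ approaches $\{0,1\}$, so $e^{\nu(\Delta'-\Delta)}\to0$ almost surely. The bound (A1) with $2\nu$ gives uniform integrability. Consequently
$$\hat{\mathbb E}e^{\nu\Delta'}\le\tfrac12e^{\nu\Delta}+C.$$

*Negative shapes.* Put $\Upsilon=\max(|w_0|,|w_1|)$. By subadditivity, $\Upsilon^{8\nu}$ is at most 1 plus the sum of the $8\nu$-th powers of the jump lengths. By (3), the mean of this sum is at most
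$$C\int|w|^{8\nu-2}|1-w|^{2\gamma_0-2}\,d^2w,$$
which is finite when $\gamma_0+4\nu<1$. Thus
$$\hat{\mathbb E}\,\Upsilon^{8\nu}<\infty.\tag{A2}$$

Next,
$$e^{-\nu\Delta'}\le(|z|^{4\nu}+\Upsilon^{4\nu})\,|w_{01}|^{-4\nu}.$$
Because $\chi'(\gamma_0)>0$,
$$\hat{\mathbb E}|w_{01}|^{-4\nu}=e^{\delta[\chi(\gamma_0-2\nu)-\chi(\gamma_0)]}<1.$$
The term containing $\Upsilon$ has finite mean by (A2) and Cauchy–Schwarz. Also $|z|^{4\nu}\sim e^{-\nu\Delta}$ as $z\to\infty$.

Combining the two cases gives $\hat{\mathbb E}D'\le\rho'D+C$ with $\rho'<1$. The same estimates with $2\nu$ give $\hat{\mathbb E}D'^2\le CD^2$. By Cauchy–Schwarz, inserting the factor $e^{\eta_0(|\xi|+2)}$ adds at most $C\eta_0D$. It remains to take $\eta_0$ small. ∎

### A.2 Reaching a cell (Lemma 2)

(a) Put $s_0=\min(r,s)$ and $\epsilon=\epsilon_0s_0$, with $\epsilon_0$ a small constant. Take two discs of radius $s/10$, centered at $\pm3s/4$ from the center of the square.

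Call an emission *soft* if it lies within $\epsilon$ of an endpoint, and *hard* otherwise. We follow the larger product through soft emissions. As long as the followed dipole has size at least $s_0/4$ and stays within distance $CR_0$ of the square, (1) shows that:

- hard emissions have total rate at most $C\ln(R_0/\epsilon)$;
- hard emissions into either disc have rate at least $c(\epsilon/R_0)^4$;
- soft emissions displace the endpoints at a mean rate at most $C\epsilon$.

We require exactly two hard emissions. The first falls in the first disc during the first half of the step, and we follow its larger product. The second falls in the other disc during the second half, and we follow the product joining the two discs. We also require the soft displacement to be less than $s_0/300$ in each of the three resulting time intervals.

With hard emissions switched off, each of these last conditions has probability at least $\frac12$, by Markov's inequality. Forbidding other hard emissions costs a factor at least $(\epsilon/R_0)^{C\delta}$. The whole event thus has probability at least $c(\epsilon/R_0)^{8+C\delta}$. On this event, the final dipole lies in the cell.

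(b) At mid-step, the cascade has infinitely many dipoles. By scale and translation invariance, there is $\epsilon_N>0$ such that, with probability at least $\frac12$, $N$ of them have size at least $\epsilon_Ns$ and lie within $s/\epsilon_N$ of $b$. Apply (a), with step $\delta/2$, independently to each of them. ∎

### A.3 Returning to the impact parameter (Lemma 3)

Let $\Gamma$ be the logarithm of the ratio between the size of the largest offspring and that of its parent. We first show that $\mu=\mathbb E\Gamma>0$.

Follow the larger product at every splitting. Its log-size is a Lévy process with jumps at least $-\ln2$. The substitution $t=w/(1-w)$ shows that its mean drift is
$$-2\int_{|t|<1}\frac{d^2t}{2\pi|t|^2}\ln|1+t|=0,$$
by the mean value property. The largest offspring is never smaller than this one, and is larger with positive probability. Hence $\mu>0$.

The same comparison gives an exponential lower tail for $\Gamma$, and (3) gives an exponential upper tail. By Lemma 2(a), $\Gamma$ is unbounded above.

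Let $\Upsilon'r$ be the greatest distance from an endpoint of the largest offspring to the endpoint $x_0$ of the parent. By (A2),
$$\mathbb P(\Upsilon'>t)\le\mathbb P(\Gamma<-\nu\ln t)+Ct^{2\gamma_0\nu-8\nu}.$$
Consequently,
$$|\Gamma|\ \text{ and }\ \ln(1+\Upsilon')\ \text{ have exponential tails.}\tag{A3}$$

Fix $N_0$ such that the maximum of $N_0$ independent copies of $\Gamma$ has mean at least $\mu+\ln2$. Let $e_1$ be the largest offspring of $d$, and continue as follows.

- If the cell of $e_k$ received at least $\kappa N_0$ offspring, it keeps at least $N_0$. Let $e_{k+1}$ be the largest offspring of $N_0$ of them.
- Otherwise, let $e_{k+1}$ be the largest offspring of $e_k$. If $e_k$ was removed, use a kept dipole of its cell instead. By (R1), this has probability at most $\kappa^2N_0/N$.

Sizes within a cell differ by less than a factor 2. Thus $\ln r(e_k)$ has conditional drift at least $\mu/2$ for large $N$. By (A3),
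$$R(e_{k+1})\le R(e_k)+\Upsilon_kr(e_k),$$
where $\ln(1+\Upsilon_k)$ and the increments of $\ln r$ have uniform exponential tails. The increment of $h_k=h(e_k)$ is at most $\ln(1+2\Upsilon_ke^{-h_k})$ minus that of $\ln r$. Hence there are constants $\lambda,h_0>0$ such that
$$\mathbb E\,e^{\lambda(h_{k+1}-h_k)}\le1-c\qquad\text{when }h_k>h_0,$$
and this expectation is at most $C$ in all cases.

When $h_k\le h_0$, consider a reference cell of side $\asymp R(e_k)$. By Lemma 2(a), it receives an offspring at the next step with probability at least $c$, and then keeps one by (R2). Let $\tau$ be the first such success.

For a large constant $K$, the mean of $(e^{\lambda h_k}+K)\mathbf 1\{\tau>k\}$ contracts by a fixed factor at each step. Therefore
$$\mathbb P(\tau>k)\le Ce^{\lambda h(d)-ck},\qquad\|\tau\|_2\le C(1+h(d)).$$
Finally, $\ln_+(s/R(d))$ is bounded by a constant plus a sum of $\tau$ terms with uniform conditional exponential tails. Its $L^2$ norm is thus at most $C\|\tau\|_2$. ∎
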